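# Small digits in many bases: Graham's problem for large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$, and any $k$ primes that are sufficiently large in terms of $k$, we prove that $\binom{2n}{n}$ is coprime to all of them for infinitely many $n$. The number of such $n\le X$ is $X^{\alpha+o(1)}$, with the exponent conjectured by Pomerance and Yu. The proof is unconditional and applies to all large pairwise coprime bases.

## 1. Introduction

By Kummer's theorem, an odd prime $p$ does not divide $\binom{2n}{n}$ exactly when all base-$p$ digits of $n$ are less than $p/2$. Erdős, Graham, Ruzsa and Straus [EGRS] proved that, for any two odd primes, infinitely many $n$ satisfy both conditions. Graham asked whether this holds for the three primes $3,5,7$.

For odd primes $p_1,\dots,p_k$, a heuristic of Pomerance [P] predicts $X^{\alpha+o(1)}$ such integers up to $X$ whenever
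$$\alpha=1-\sum_{i=1}^k\frac{\log\big(2p_i/(p_i+1)\big)}{\log p_i}\tag{1.1}$$
is positive. Yu stated this prediction in [Y, Conjecture 1.4]. The best previous results known to me are the following.

* For two primes, Yu [Y] proved the lower bound $\gg\log X$. For more bases he obtained infinitely many integers when only boundedly many digits are forbidden. He also derived a positive answer to Graham's question from Schanuel's conjecture and a conjecture on radial projections. Miwa [Mi] has since given a counterexample to the general form of the latter.
* Improving on Croot, Mousavi and Schmidt [CMS], Bloom and Croot [BC] proved that for $k$ large bases there are infinitely many $n$ with all but $\varepsilon\log n$ digits small. They conjectured that no exceptional digits are needed.
* The upper bound $X^{\alpha+o(1)}$ was proved by Burrell and Yu [BY] under Schanuel's conjecture. It follows unconditionally from the slicing theorem of Corso and Shmerkin [CS].

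To my knowledge, infinitude had not been established for any triple of odd primes, nor the conjectured lower bound for any pair.

**Theorem 1.** *Let $k\ge2$ and $0<\kappa\le1$. There is an effectively computable $g_0(k,\kappa)$ with the following property. Let $g_1,\dots,g_k\ge g_0$ be pairwise coprime, and let $D_i$ be integers with $\kappa g_i\le D_i\le g_i$. Let $\mathcal N(X)$ count the positive integers $n\le X$ such that, for every $i$, all base-$g_i$ digits of $n$ are less than $D_i$. Then*
$$\mathcal N(X)=X^{\alpha+o(1)},\qquad \alpha=1-\sum_{i=1}^k\frac{\log(g_i/D_i)}{\log g_i}>0 .$$
*More precisely, for every $\varepsilon>0$ and all large $x$ there is $X\in[x^{1-\varepsilon},x^{1+\varepsilon}]$ with $\mathcal N(X)\asymp_{k,\kappa}X^\alpha$.*

**Corollary 2.** *For any distinct primes $p_1,\dots,p_k\ge g_0(k,1/2)$, there are infinitely many $n$ with $\gcd\big(\binom{2n}{n},p_1\cdots p_k\big)=1$. Their number up to $X$ is $X^{\alpha+o(1)}$, with $\alpha$ as in (1.1).*

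The threshold $g_0$ is very large, and the particular triple $3,5,7$ remains open. The $o(1)$ is ineffective.

**Outline.** Fourier analysis reduces the theorem to bounding a sum over approximate linear relations among powers of the $g_i$. A relation of weight $w$ contributes at most $e^{-w}$. We cannot exclude long relations of small weight, so we count them. For suitable $X$, Theorem 8.1 shows that there are $O(e^{(1-c)W})$ relations of weight at most $W$, *whatever their length*. The proof has three parts.

1. The quantitative Subspace Theorem shows that every family of relations has a large subfamily that branches at only $O(W)$ scales (§§4–6).
2. Linear forms in logarithms bound families that have a small common support (§7).
3. An entropy argument, applied to sums of random relations, reduces the general case to that of a common support (§8).

Fourier $\ell^1$ bounds for restricted digits are used in [Ma], and related estimates in [BC]. Applying Baker's theory at gaps in digit expansions is an idea of Stewart [St]. For the use of the quantitative Subspace Theorem on digits, compare [BE].

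## 2. Notation and tools

Put $g=\min g_i$ and $G=\max g_i$. The symbol $C_*$ denotes effective constants depending only on $k$ and $\kappa$. All other constants may also depend on the bases. Vectors and exterior products carry the maximum norm. Fix
$$\theta=2^{-k},\qquad \lambda=\frac{\theta}{40},\qquad \delta=\frac{\lambda}{2k},\qquad \chi=\frac{\theta\delta}{16k},\qquad \varepsilon_0=\chi\lambda .$$

We use three published results. A tuple is *nondegenerate* if none of its nonempty subsums vanishes.

**(B)** (Baker–Wüstholz [BW].) Let $Q>0$ be rational, with numerator and denominator at most $e^H$, where $H\ge1$. Let $a,a'$ be integers of absolute value at most $B$, where $B\ge3$. If $Qg_i^ag_j^{a'}\ne1$, then $|Qg_i^ag_j^{a'}-1|\ge\exp(-CH\log B)$.

**(E)** (Evertse [E].) Fix $n$, $\varepsilon>0$ and a finite set of primes. Every nondegenerate $n$-tuple of integers composed of these primes satisfies $|x_1+\dots+x_n|\gg\max|x_i|^{1-\varepsilon}$.

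**(EF)** (Evertse–Ferretti [EF, Theorem 1.2 and (1.7)].) Let $n\ge2$ and $0<\delta'\le1$. Let $V$ be a finite set of places of $\mathbb Q$ containing $\infty$. For $\mathfrak p\in V$, let $L_{1\mathfrak p},\dots,L_{n\mathfrak p}$ be distinct forms from $\{X_1,\dots,X_n,X_1+\dots+X_n\}$. Let $c_{i\mathfrak p}$ be reals with $\sum_ic_{i\mathfrak p}=0$ for each $\mathfrak p$ and $\sum_{\mathfrak p}\max_ic_{i\mathfrak p}\le1$. Consider those $Q\ge n^{1/\delta'}$ for which some nondegenerate $x\in\mathbb Q^n$, integral outside $V$, satisfies
$$\prod_{\mathfrak p\in V}\max_i\big(|L_{i\mathfrak p}(x)|_{\mathfrak p}\,Q^{-c_{i\mathfrak p}}\big)\le Q^{-\delta'} .$$
These $Q$ lie in at most $10^54^nn^{10}\delta'^{-2}\log(6n/\delta')$ intervals of the form $[Q_j,Q_j^\omega)$, where $\omega=\delta'^{-1}\log 6n$.

### Words

A *slot* is a pair $(i,j)$ with $1\le i\le k$ and $j\in\mathbb Z$. We regard it as a point on the real line, at *position* $j\log g_i$. A *word* $m$ assigns integer digits $m(i,j)$ to the slots, with finite support and $|m(i,j)|<g_i$. It is *reduced* if $-g_i/2<m(i,j)\le g_i/2$ throughout. The difference of two reduced words is a word. Put
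$$a_i(m)=\sum_jm(i,j)g_i^j,\qquad a(m)=(a_i(m))_{i\le k},\qquad \sigma(m)=\sum_ia_i(m).$$
If $m\ne0$ then $a(m)\neq0$. In this case we define the *start* $s(m)=\log|a(m)|$, the *direction* $v(m)=a(m)/|a(m)|$, and the *depth* $s(m)-\log|\sigma(m)|$, which may be infinite.

Let $e_i(t)=\lceil t/\log g_i\rceil$. The digits at positions below $t$ contribute at most $g_i^{e_i(t)}<Ge^t$ to $|a_i(m)|$. The other digits contribute an integer multiple of $g_i^{e_i(t)}$. Hence
$$\text{every nonzero word has a nonzero digit within } C_0:=\log 4G\text{ of its start.}\tag{2.1}$$

The *weight* of $m$ is $w(m)=\sum\log(1+\beta|m(i,j)|)$, where $\beta=\beta(\kappa)\in(0,1]$ is fixed in Lemma 3.2. It is comparable to the number of nonzero digits.

Put $u_i(t)=g_i^{e_i(t)}e^{-t}\in[1,g_i)$. Reduced words supported in $[t,\infty)$ correspond bijectively to vectors $A\in\mathbb Z^k$, through $a_i(m)=A_ig_i^{e_i(t)}$. Under this correspondence $\sigma(m)=e^t\langle u(t),A\rangle$, and $w(A):=w(m)$ does not depend on $t$.

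### Families

Let $\tau<0$. A *$\tau$-relation* is a nonzero word supported in $[\tau,0]$ with $|\sigma(m)|\le e^\tau$. Its start $s$ lies in $[\tau,\log G]$, and its depth is at least $s-\tau$.

A *$\tau$-family* is a set $F$ of reduced words supported in $[\tau,0]$ whose values $\sigma(m)$ lie in an interval of length $e^\tau$. Differences of distinct members are $\tau$-relations. We call their starts the *starts of $F$*, and write $J(F)$ for the set of integer parts of these starts.

The diameter of a family means the diameter of its image under $a$. A subfamily of diameter less than $e^{j+1}$ splits into $3^k$ parts of diameter less than $e^j$, and no splitting is needed if $j\notin J(F)$. Thus
$$|F|\le3^{k|J(F)|}.\tag{2.2}$$

## 3. Fourier reduction and averaging

**Lemma 3.1.** *If $g_0$ is large, then $\sum_{|A|\le Y}e^{-w(A)}\le C_*Y^{\varepsilon_0}$ for all $Y\ge1$.*

*Proof.* If the leading reduced digit of $A_i$ is $d$, at index $j$, then $|A_i|\ge|d|g_i^j/3$. So only indices $j\le j_0=\lfloor\log(3Y)/\log g_i\rfloor$ occur, and the digit at $j_0$ has size at most $3Y$. The sum over $A_i$ is therefore at most $(C_*\log g_i)^{j_0}C_*\log 3Y\le C_*Y^{\varepsilon_0/k}$. ∎

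Let $\mathcal W(\tau)$ be the set of nonzero reduced words supported on the slots in $[\tau,0)$ together with the slot $(1,0)$. Put
$$Z(\tau)=\sum_{m\in\mathcal W(\tau)}\frac{e^{-w(m)}}{(1+e^{-\tau}|\sigma(m)|)^{2}} .$$

**Lemma 3.2.** *There is an effective $z_0(k,\kappa)>0$ such that, if $X=e^{-\tau}$ is large and $Z(\tau)\le z_0$, then $\mathcal N(X)\asymp_{k,\kappa}X^\alpha$.*

*Proof.* Let $n_i=\lfloor\log X/\log g_i\rfloor=-e_i(\tau)$. Let $f_i$ be the indicator function of the residues modulo $g_i^{n_i}$ whose digits are all less than $D_i$. Its frequencies are the numbers $\xi_i=\sum_{j=1}^{n_i}d_jg_i^{-j}$ with reduced digits $d_j$. The Fourier coefficient at $\xi_i$ has modulus
$$(D_i/g_i)^{n_i}\prod_{j=1}^{n_i}|\varphi_i(g_i^{j-1}\xi_i)|,\qquad \varphi_i(t)=\frac{\sin\pi D_it}{D_i\sin\pi t}.$$
With $z=D_i\|t\|$, we have the elementary bound $|\varphi_i(t)|\le(1+c\min(z,z^2))^{-1}$ for an absolute $c\in(0,1]$. Also $\|g_i^{j-1}\xi_i\|\ge|d_j|/(3g_i)$. So the $j$th factor is at most $(1+\beta|d_j|)^{-1}$, where $\beta=c\kappa^2/9$.

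For a fixed smooth compactly supported $\psi$, Poisson summation now gives
$$\sum_n\psi(n/X)\prod_if_i(n)=X\prod_i(D_i/g_i)^{n_i}\Big(\int\psi+O_{k,\psi}(Z(\tau))+o(1)\Big).$$
Indeed, the dual terms are indexed by $(\xi_1,\dots,\xi_k)$ and an integer $h$, and carry a factor $O_\psi\big((1+X|h+\sum\xi_i|)^{-2}\big)$. If $|h|\le2k$, regard $h$ as the digit in slot $(1,0)$. The other $h$ contribute $O(X^{\varepsilon_0-2})$ inside the bracket, by Lemma 3.1.

The factor before the bracket lies between $X^\alpha$ and $\kappa^{-k}X^\alpha$. For the upper bound take $\psi\ge1_{[0,1]}$. For the lower bound take a nonzero $\psi\geq 0$ supported in $[\kappa/2,\kappa]$. The remaining digit $\lfloor n/g_i^{n_i}\rfloor$ is then less than $\kappa g_i\le D_i$. ∎

The next estimate replaces joint equidistribution of the $u_i(t)$, which is not known for $k\ge3$.

**Lemma 3.3.** *There is $C_1\geq 1$ such that, for $A\in\mathbb Z^k\setminus\{0\}$, $y\ge1$ and any interval $T$ of length at least $C_1|A|^{C_1}$, the set $E=\{t\in T:|\langle u(t),A\rangle|\le y\}$ has relative measure at most*
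$$C_*\Big(\frac{y}{|A|\log g}\Big)^{\theta}.$$

*Proof.* Say $|A_1|=|A|$, and let $\rho$ be the relative measure. We may assume $\rho\ge(|A|\log g)^{-\theta}$. We eliminate the coordinates $k,k-1,\dots,2$ in turn.

Partition $E$ according to which of the inequalities $u_i(t)<\sqrt{g_i}$ hold. Take a part $E'$ of relative measure $\rho'\ge2^{-k}\rho$. If $t,t+s\in E'$, then $u_i(t+s)=\ell_iu_i(t)$, where $\ell_i$ is the only element of $e^{-s}g_i^{\mathbb Z}$ in $(g_i^{-1/2},g_i^{1/2})$.

Let $R=\lceil4/\rho'\rceil$. By Dirichlet's theorem and (B), some positive multiple of $\log g_1$ of size $O(R)$ has distance between $cR^{-C}$ and $1/(4R)$ from $(\log g_k)\mathbb Z$. Taking multiples of it, we find $s_1,\dots,s_R\in(\log g_1)\mathbb Z\cap[0,CR^C]$ that are $1/(2R)$-separated modulo $\log g_k$.

If $C_1$ is large, the sets $E'-s_r$ lie in an interval of length $2|T|$. Their total measure is at least $4|T|$, so two of them overlap in measure at least $4|T|/R^2$. For the corresponding difference $s$ we have $\ell_1=1$ and $|\log\ell_k|\ge1/(2R)$. Combining the inequalities at $t$ and $t+s$ gives
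$$\Big|A_1u_1(t)+\sum_{1<i<k}A_i\frac{\ell_i-\ell_k}{1-\ell_k}u_i(t)\Big|\le\frac{1+\ell_k}{|1-\ell_k|}\,y\le\frac{C_*y}{\rho}$$
on a set of relative measure at least $\rho^2/C_*$.

This step also works for real coefficients. After $k-1$ steps we have $|A|u_1(t)\le y_1:=C_*y\rho^{-2^{k-1}}$ on a set of relative measure at least $\rho^{2^{k-1}}/C_*$. On each period, $\log u_1$ is uniformly distributed in $[0,\log g_1)$. So this relative measure is at most $2y_1/(|A|\log g_1)$, and the lemma follows. ∎

## 4. Sparse words

In this section $\Lambda$ is any integer that is sufficiently large in terms of the bases, and $b=\lfloor\Lambda^{1/(2k)}\rfloor$. The *cells of level $j$* are the intervals $[z\Lambda^j,(z+1)\Lambda^j)$ with $z\in\mathbb Z$. Each has $\Lambda$ *children*, of level $j-1$.

A word with start $s$ is *crowded at level $j\geq 1$* if its support in $[s-\Lambda^j,s]$ meets more than $b$ cells of level $j-1$.

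Consider a matrix whose $p$ rows are directions of words of depth at least $d$. Write $\Delta_{\mathcal C}$ for its minor on a set $\mathcal C$ of $p$ columns. Each row sum has absolute value at most $e^{-d}$, so for $c\in\mathcal C$,
$$|\Delta_{\mathcal C}|\le\sum_{c'\notin\mathcal C}|\Delta_{(\mathcal C\setminus\{c\})\cup\{c'\}}|+k!\,e^{-d}.\tag{4.1}$$

Let $j\ge1$, $h=\Lambda^{j-1}$ and $L=\Lambda^j$. Call $j$ *$r$-exceptional* if there are words $m_1,\dots,m_p$, with $2\le p\le k$, starts $s_i$ and directions $v_i$, such that:

* each has depth at least $L$ and is not crowded at level $j$;
* the starts lie in an interval of length $\Lambda^rL$, and $|s_p-s_i|\ge\Lambda L$ for $i<p$;
* $|v_1\wedge\dots\wedge v_{p-1}|\ge e^{-h}$, but $|v_1\wedge\dots\wedge v_p|<e^{-L}$.

**Lemma 4.1.** *The number of $r$-exceptional levels is $O_\Lambda(\Lambda^{(k+2)r})$.*

*Proof.* Choose a coordinate $c_0$ in which $v_p$ has absolute value $1$. By (4.1), the first $p-1$ rows have a minor of size at least $e^{-h}/(2k)$ that avoids column $c_0$. Adjoin $c_0$ to its columns to obtain a set $\mathcal C$.

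Delete the digits of $m_i$ at positions below $s_i-L$. Each $a_c(m_i)$ becomes a sum of at most $b+1$ terms: one from the digits at positions at least $s_i$, and one from each occupied cell below $s_i$. Each term is an integer of size at most $Ge^h$ times a power $g_c^e$ with $e\log g_c=s_i+O(L)$.

Expand the determinant of the truncated values on the columns $\mathcal C$. It has at most $k!(b+1)^k=O(\sqrt\Lambda)$ nonzero terms. Each has the form
$$z\prod_{c\in\mathcal C}g_c^{e_c},\qquad z\in\mathbb Z,\quad |z|\le(Ge^h)^k,\quad e_c\log g_c=s_{\pi(c)}+O(L),\tag{4.2}$$
for a bijection $\pi:\mathcal C\to\{1,\dots,p\}$. Call $\pi^{-1}(p)$ the *class* of the term. After division by $e^{s_1+\dots+s_p}$, the sum of all terms is $O(e^{-L})$, whereas the sum of the terms of class $c_0$ has size $\gg e^{-h}$.

Repeatedly delete vanishing subsums that lie within one class. This does not change the class sums. We claim that the remaining terms include a nondegenerate tuple $(x_1,\dots,x_n)$ with
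$$|x_1+\dots+x_n|_{\mathfrak p_0}\le e^{-L/2}|x_1|_{\mathfrak p_0}\tag{4.3}$$
for some $\mathfrak p_0$ in $V=\{\infty\}\cup\{\text{primes dividing }g_1\cdots g_k\}$. Necessarily $n\ge2$.

If the remaining terms are nondegenerate, take all of them, with $x_1$ the largest and $\mathfrak p_0=\infty$. Otherwise, a minimal vanishing subsum $x_0+\dots+x_n=0$ contains terms $x_0,x_1$ of different classes. If $c$ is one of these classes, the exponents of $g_c$ in the two terms differ by $\gg\Lambda L$. Take a prime $\mathfrak p_0\mid g_c$. By coprimality, after possibly exchanging the two terms, $|x_0|_{\mathfrak p_0}\le e^{-L}|x_1|_{\mathfrak p_0}$. This proves the claim.

Divide the tuple by $\prod_{c\in\mathcal C}g_c^{e_c(s_1)}$. Take $L_{i\mathfrak p}=X_i$ and $y_{i\mathfrak p}=\log|x_i|_{\mathfrak p}$, except that $L_{1\mathfrak p_0}=X_1+\dots+X_n$ and $y_{1\mathfrak p_0}=\log|x_1|_{\mathfrak p_0}-L/2$. Then $|L_{i\mathfrak p}(x)|_{\mathfrak p}\le e^{y_{i\mathfrak p}}$. By (4.2) and the product formula,
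$$\sum_{i,\mathfrak p}y_{i\mathfrak p}\le nk(h+\log G)-L/2\le-L/4 .$$
Round $y_{i\mathfrak p}/L$ up to a multiple $z_{i\mathfrak p}$ of $1/(8n|V|)$. Then $\sum z_{i\mathfrak p}\le-1/8$ and $z_{i\mathfrak p}=O(\Lambda^r)$. By (4.2), once the integers $\lfloor(s_i-s_1)/L\rfloor$ are known, there are $O_\Lambda(1)$ possibilities for the data $(n,\mathfrak p_0,(z_{i\mathfrak p}))$. So there are $O_\Lambda(\Lambda^{(k-1)r})$ possibilities in all.

Fix one of them. With $B=C\Lambda^r$, the hypotheses of (EF) hold for
$$c_{i\mathfrak p}=\frac1B\Big(z_{i\mathfrak p}-\frac1n\sum_{i'}z_{i'\mathfrak p}\Big),\qquad Q=e^{BL},\qquad \delta'=\frac1{8nB}.$$
There are $O_\Lambda(r\Lambda^{2r})$ intervals for $Q$, and each accounts for $O_\Lambda(r)$ values of $j$. This gives the stated bound. ∎

No level is $0$-exceptional. Let $r(n)$ be the largest integer $r\in[0,n/2]$ such that no $j$ with $|j-n|\le r$ is $r$-exceptional. Then $|r(n+1)-r(n)|\le1$. Lemma 4.1 gives $\#\{n:r(n)<r\}=O_\Lambda(r\Lambda^{(k+2)r})$, so
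$$\sum_n\Lambda^{-(k+3)r(n)}<\infty.\tag{4.4}$$
In particular $r(n)\to\infty$. Call a word *thin at level $n$* if it is crowded at no more than $r(n)/(2k^2)$ of the levels in $(n-r(n),n]$.

**Lemma 4.2.** *Let $n\le n'$, with $n$ large in terms of $\Lambda$. Consider words of depth at least $\Lambda^{n'-3}$ that are thin at every level in $[n,n']$. Suppose their starts are $\Lambda^{n-1}$-separated and lie in an interval of length $\Lambda^{n'}$. Then there are fewer than $3^k$ of them.*

*Proof.* Suppose the set $P_k$ of starts has at least $3^k$ points. Given $P_i$ with $i\geq 2$, cut its convex hull into three equal intervals, and let $P_{i-1}$ consist of the points in the most populated one. Choose an extreme point $s_i$ of $P_i$ at distance at least $\frac13\operatorname{diam}P_i$ from $P_{i-1}$. Finally choose $s_1\in P_1$. Let $v_1,\dots,v_k$ be the corresponding directions.

There are integers $n\le n_2\le\dots\le n_k\le n'$ with $\Lambda^{n_i-1}\le\operatorname{diam}P_i\le\Lambda^{n_i}$. We may assume $r(n_i)\ge4k$. By thinness, there is a level
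$$j_i\in\Big(n_i-\frac{k-i+2}{k}\,r(n_i),\ \ n_i-\frac{k-i+1}{k}\,r(n_i)\Big]$$
at which none of the $k$ words is crowded. The function $n\mapsto n-tr(n)$ is nondecreasing for $0\le t\le1$, so $j_2<\dots<j_k$. Moreover $n_i-r(n_i)<j_i\le n_i-4$, and $j_i$ is not $r(n_i)$-exceptional.

The first $i$ words satisfy the first two conditions for $j_i$ to be $r(n_i)$-exceptional, so the third condition fails. By induction, $|v_1\wedge\dots\wedge v_i|\ge\exp(-\Lambda^{j_i})$. For $i=k$ this contradicts (4.1), which bounds the determinant by $k!\exp(-\Lambda^{n'-3})$. ∎

For a finite set $S$ of slots, call a cell of level at least $1$ *heavy for $S$* if it and its left neighbour together have more than $b/2$ children meeting $S$. Sum the quantity (number of children meeting $S$) $-\,1$ over all cells of level at least $1$ that meet $S$. The total is at most $|S|$. Hence
$$\text{at most }16|S|/b\text{ cells, of all levels together, are heavy for }S.\tag{4.5}$$
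If a word supported on $S\cup S'$ is crowded at level $j$, then the level-$j$ cell containing its start is heavy for $S$ or for $S'$.

## 5. Good values of $\tau$

Fix a large value $\Lambda_0$ of $\Lambda$ with $\Lambda_0\ge\max(C_1,2^{2C_1/\theta},20\cdot3^k)$. Cells in this section refer to $\Lambda_0$.

Let $B_n(\nu)$ be the set of starts $s$ of words that have depth at least $\Lambda_0^{n-3}$ and fewer than $\nu$ nonzero digits in $[s-\Lambda_0^{n-3},s]$. Let $\nu(n)$ be the largest integer $\nu\in[0,n]$ such that $B_n(\nu)$ meets at most $2\cdot3^k$ children of each level-$n$ cell. Put $B_n=B_n(\nu(n))$.

**Lemma 5.1.** *For every $\varepsilon>0$, $\sum_ne^{-\varepsilon\nu(n)}<\infty$.*

*Proof.* Apply §4 with $\Lambda=\Lambda_0^d$ and $n'=\lceil n/d\rceil$. Then $\Lambda^{n'-1}\le\Lambda_0^{n-1}$, $\Lambda_0^n\le\Lambda^{n'}$ and $\Lambda^{n'-3}\le\Lambda_0^{n-3}$.

A word crowded at level $j$ has at least $b-1$ nonzero digits in $[s-\Lambda^j,s-\Lambda^{j-1})$. So if $\nu\le(b-1)\big(r(n')/(2k^2)-3\big)$, all words defining $B_n(\nu)$ are thin at level $n'$. Apply Lemma 4.2 at the single level $n'$, to starts in non-adjacent children. For large $n$ it gives
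$$\nu(n)\ge\min\Big\{n,\ (b-1)\Big(\frac{r(n')}{2k^2}-3\Big)-1\Big\}.$$
Since $b/\log\Lambda\to\infty$ as $d\to\infty$, the lemma follows from (4.4). ∎

Fix an integer $q\ge1$. From now on constants other than $C_*$ may depend on $q$, but they never depend on $\tau$. Call $n\ge2$ *protected* if $\Lambda_0^{n+q}\le|\tau|$. Call $\tau<0$ **good** if
$$\operatorname{dist}(\tau,B_n)\ge\Lambda_0^{n-1}\quad\text{for every protected }n .$$

Define the *zones* $T_1=[\tau,\tau+1)$ and $T_n=\tau+[\Lambda_0^{n-2},\Lambda_0^{n-1})$ for $n\geq2$. All but $O(1)$ of the zones meeting $[\tau,\log G]$ have protected index. Put $T_n^+=\tau+[\Lambda_0^{n-3},\Lambda_0^{n-1})$. Each point lies in at most two of the sets $T_n^+$. For good $\tau$ and protected $n$, the definitions give:

> **(5.1)** Every word with start $s\in T_n$ and depth at least $(s-\tau)/2$ has at least $\nu(n)$ nonzero digits in $T_n^+$.

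**Lemma 5.2.** *For every $\eta>0$ there is $L^*(\eta)$ with the following property. If $\tau$ is good and $S$ is a finite set of slots, then any $L^*(\eta)$-separated set of starts of $\tau$-relations supported on $S$ has at most $\eta|S|+O_\eta(1)$ elements.*

*Proof.* Take $L^*=\Lambda_0^{n_*}$ with $n_*$ large, and let $r_*=\min_{n\ge n_*}r(n)$. Repeatedly remove a group of $3^k$ starts lying in one zone, always choosing a group of least diameter. At the end, fewer than $3^k$ starts remain in each zone. By (5.1) and $\nu(n)\to\infty$, at most $\eta|S|/2+O_\eta(1)$ starts remain in total.

Consider a removed group in $T_n$, of diameter $d\in(\Lambda_0^{n'-1},\Lambda_0^{n'}]$. Then $n_*\le n'\le n-1$. By Lemma 4.2, one of its relations fails to be thin at some level in $[n_*,n']$. The start of this relation therefore lies in at least $r_*/(2k^2)-2$ heavy cells of level at most $n'-2$. Charge these cells.

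A charged cell meets at most two zones and has length less than $d$. By minimality of $d$, it contains fewer than $2\cdot3^k$ remaining starts just before it is first charged. So it is charged at most $2\cdot3^k$ times. By (4.5), the number of groups is $O(|S|/r_*)$. Now take $n_*$ large. ∎

## 6. Large subfamilies with few starts

**Proposition 6.1.** *Let $\varepsilon>0$ and $W\ge1$, and let $\tau$ be good. Every $\tau$-family $F$ with all weights at most $W$ has a subfamily $F'$ with*
$$|F'|\gg_\varepsilon e^{-\varepsilon W}|F|,\qquad |J(F')|=O_\varepsilon(W).$$

*Proof.* **Step 1: few zones.** Classify each $m\in F$ by the set of protected $n$ for which $m$ has at least $\nu(n)/2$ nonzero digits in $T_n^+$. Such a set satisfies $\sum\nu(n)\le CW$. For any $\varepsilon'>0$, the number of these sets is at most $e^{\varepsilon'CW}\prod_n(1+e^{-\varepsilon'\nu(n)})$. By Lemma 5.1 there are thus $O_\varepsilon(e^{\varepsilon W/3})$ classes. Pass to the largest class. By (5.1), its starts lie in $O(W)$ zones.

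Now use the cells of a large $\Lambda=\Lambda(\varepsilon)$. The *root* of a start $s\geq\tau+1$ is the cell of level $\lfloor\log_\Lambda(s-\tau)\rfloor$ containing it. There are $O_\Lambda(W)$ roots. A level-$n$ cell is *active* for a subfamily if it contains a start $s$ of that subfamily with $s-\tau\ge\Lambda^n$.

**Step 2: a partition.** A *witness* for $m$ at a level-$n$ cell $I$ is a chain of cells $I=I_n\supset I_{n-1}\supset\dots\supset I_{n-r(n)+1}$, of which more than $r(n)/(4k^2)$ are heavy for the support of $m$. If $m-m'$ starts in $I$ and neither word has a witness at $I$, then $m-m'$ is thin at level $n$.

We process the levels downwards, from the highest root to a large fixed level $n_0$. We maintain a partition of the family. Each part has its own set of *marked* cells, initially empty. At level $n$, do the following in each part.

1. Examine every unmarked active cell of level $n$.
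2. For each word and each examined cell, record one witness if there is any, and otherwise record "none".
3. Split the part according to these records.
4. In each new part, mark all cells of the recorded witnesses.

The witnesses recorded in the history of a part are disjoint. Indeed, if a new chain met an older one, its top cell would lie on the older chain and would already be marked. By (4.5), the total length of these witnesses is at most $M=CW/b$, with $C$ independent of $\Lambda$.

**Step 3: few active cells.** After level $n$ has been processed, take an unmarked active level-$n$ cell of some part, and a start $s$ that makes it active. Move up through the cells containing $s$, stopping at the root of $s$ or just before the first marked cell. We stop at a cell $I$ that is a root or a child of a marked cell.

Every cell visited was examined, with the record "none". So the relation starting at $s$ is thin at all levels from $n$ to the level of $I$. By Lemma 4.2, each $I$ arises from at most $2\cdot3^k$ level-$n$ cells. Hence the part has $O_\Lambda(W)$ active cells of level $n$.

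Every active cell at the next level is a root or a child of one of these. Therefore at most $C_\Lambda W$ cells are examined in each part at each level, where $C_\Lambda$ does not depend on $n_0$. Also, every final part $F'$ has $|J(F')|=O_{\Lambda,n_0}(W)$.

**Step 4: few parts.** Give each final part the mass $\Lambda^{-(k+4)\ell}$, where $\ell\le M$ is the total length of its witnesses. Each mass is at least $e^{-\varepsilon W/3}$, provided $\Lambda$ is large. A level-$n$ cell has at most $\Lambda^{r(n)}$ possible witnesses, so the total mass is at most
$$\prod_{n\ge n_0}\big(1+\Lambda^{-(k+3)r(n)}\big)^{C_\Lambda W}.$$
By (4.4), this is at most $e^{\varepsilon W/3}$ for large $n_0$. So there are at most $e^{2\varepsilon W/3}$ final parts, and we take the largest. ∎

## 7. Families with a common support

### 7.1 Regular blocks

Let $L$ be a large integer. An *$L$-block* is an interval $I=[t,t+L)$ with $t\in L\mathbb Z$, and we write $I^-=I-L$. Put $K=1+2kG$ and
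$$\Pi(t,y)=\sum e^{-w(A)-w(A')},$$
where the sum is over $A,A'\in\mathbb Z^k$ with $|A|,|A'|\le e^{3L}$, $|A-A'|\ge e^y$ and $|\langle u(t),A-A'\rangle|\le K$. Call $I$ *regular* if
$$\Pi(t,\delta L)\le e^{-\theta\delta L/2}\quad\text{and}\quad\Pi(t-L,L/2)\le e^{-\theta L/4}.$$

Suppose $|\langle u(t),B\rangle|\le K$. Then for each $t'\in(t-1,t]$ we have $|\langle u(t'),B'\rangle|\le eK$ for one of the at most $2^k$ vectors $B'$ with $B_i'\in\{B_i,g_iB_i\}$. So Lemma 3.3 also controls averages over integers $t$.

Let $Y=e^{C_2L}$, with $C_2$ a large constant. By Lemmas 3.1 and 3.3, the average of $\Pi(t,y)$ over the integers in any interval of length $Y$ is $O(e^{6\varepsilon_0L-\theta y})$. By Markov's inequality, such an interval meets $O(Ye^{-\theta\delta L/4})$ irregular blocks. Hence there is a constant $c_1\in(0,1/2)$ such that, for large $L$:

> **(7.1)** Every interval of length $Y$ contains at most $Y^{1-2c_1}$ slots that lie within $C_0$ of an irregular block.

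**Lemma 7.1.** *Let $I=[t,t+L)$ be regular, with $t-L\ge\tau$. Let $F$ be a $\tau$-family of diameter less than $e^{t+L}$ whose words have weight at most $w$ on $I$ and at most $w^-$ on $I^-$. Then $F$ splits into $O(e^{(1-2\chi)w+\chi w^-})$ parts of diameter less than $e^t$. The implied constant does not depend on $L$.*

*Proof.* By the diameter bound, the contribution to $a(m)$ of the digits at positions at least $t+L$ takes $O(1)$ values. Fix one of them.

For $t'\in\{t,t-L\}$, the restrictions of the words to $[t',t+L)$ correspond to vectors $A$ with $|A|\le e^{3L}$. Any two of these satisfy $|\langle u(t'),A-A'\rangle|\le K$. Let $N$ be the number of distinct restrictions to $I$. Words with the same restriction to $I$ are within $2Ge^t$ of each other, so $O(N)$ parts always suffice. We may assume $w\le2kL$, since no word has greater weight on $I$.

*Case 1: $w\ge\lambda L$.* Counting pairs and using regularity gives
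$$N^2\le N(3e^{\delta L})^k+e^{2w-\theta\delta L/2}.$$
Hence $N\ll e^{w/2}+e^{w-\theta\delta L/4}\ll e^{(1-2\chi)w}$.

*Case 2: $w<\lambda L$ and $w^-\ge3\lambda L$.* Lemma 3.1 gives $N\ll e^{w+\varepsilon_0L}\le e^{(1-2\chi)w+\chi w^-}$.

*Case 3: $w+w^-<4\lambda L$.* Take $t'=t-L$. A pair with $|A-A'|\ge e^{L/2}$ would contribute at least $e^{-8\lambda L}>e^{-\theta L/4}$ to $\Pi(t-L,L/2)$. So there is no such pair, and the diameter is already $O(e^{t-L/2})$, which is less than $e^t$. ∎

### 7.2 Irregular blocks

**Lemma 7.2.** *Given $\eta\in(0,1)$ and $L_0$, there is a finite set $\mathcal L$ of integers, all at least $L_0$, with the following property. For every good $\tau$ and finite set $S$ of slots, there are $L\in\mathcal L$ and $D\subset S$ with $|D|=O(\eta|S|)$ such that the set*
$$\{x\in S:\ x\text{ is within }C_0\text{ of a point of an irregular }L\text{-block that is the start of a }\tau\text{-relation supported on }S\setminus D\}$$
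*has size $O(\eta|S|)+O_{\eta,L_0}(1)$.*

*Proof.* Let $\mu(x,V)$ be the number of slots of $S$ within distance $V$ of $x$. Partitioning the line into intervals of length $V$ shows the following.

> **(7.2)** If a subset of $S$ has at most $E$ points in each interval of length $V$, then at most $3E|S|/M$ of its points satisfy $\mu(x,V)>M$.

**Parameters.** We use $\lceil k/\eta\rceil$ stages. Each has an input $y$ and an output $y'$, which is the input of the next stage. The first input is $C_0$. Given $y$, choose $L\ge L_0$ very large in terms of $y$ and $\eta$, and put
$$Y=e^{C_2L},\qquad E=\exp(Y^{1-c_1/2}),\qquad V_j=\exp(2^jc_2Y),\qquad \zeta_j=(\log V_j)^{-c_1/6}\quad(j\ge0).$$
Here $c_2>0$ is a small constant depending on the constant in (B). Taking $L$ large ensures $\sum_j\zeta_j\le\eta^2$. Choose $j_*$ with $V_{j_*}\ge L^*(\eta/E)$, and put $y'=10V_{j_*}$. Let $\mathcal L$ be the set of the chosen values of $L$.

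**The set $D$.** Fix a stage and $j<j_*$. Given $h$, put $h'=h(\log V_j)^2$, and call $x\in S$ *slow* if
$$\mu(x,4h')\le(1+\zeta_j)\,\mu(x,h/4).$$
The interval $[V_j^{1/4},V_j^{1/2}]$ contains $\gg\log V_j/\log\log V_j$ disjoint intervals of the form $[h/4,4h']$.

Call $x$ a *candidate* if $\mu(x,V_j)\le E\log V_j$. A candidate has $\log\mu(x,V_j)\ll(\log V_j)^{1-c_1/2}$. So it fails to be slow for only $O((\log V_j)^{1-c_1/3})$ of these choices of $h$. We can therefore choose $h=h_j$ so that at most $\zeta_j|S|$ candidates are not slow.

Put into $D$ every slot of $S$ whose distance from some slow point lies in $(h,h']$. To count these slots, take a maximal set of slow points $x_\iota$ with mutual distances greater than $h/2$. The number of slots added is at most
$$\sum_\iota\big(\mu(x_\iota,4h')-\mu(x_\iota,h/4)\big)\le\zeta_j\sum_\iota\mu(x_\iota,h/4)\le\zeta_j|S| .$$
Doing this for all stages and all $j$ gives $|D|=O(\eta|S|)$. For the rest of the proof, "relation" means a $\tau$-relation supported on $S\setminus D$.

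**Choice of stage.** For $x\in S$, let $\operatorname{rk}(x,y)$ be the largest $p$ for which there are $p$ relations with starts in $[x-y,x+y]$ and $|v_1\wedge\dots\wedge v_p|\ge e^{-y}$. This is nondecreasing in $y$ and lies between $0$ and $k$. Hence there is a stage at which all but $\eta|S|$ points are *stable*, meaning that $\operatorname{rk}(x,y)=\operatorname{rk}(x,y')$. Use the $L$ of this stage.

Let $\mathcal X$ be the set in the statement of the lemma. Discard from it the unstable points and the $O_{\eta,L_0}(1)$ points with $x<\tau+2y'$. Also discard the points with $\mu(x,Y)>Y^{1-c_1}$. By (7.1) and (7.2), there are at most $3Y^{-c_1}|S|\le\eta|S|$ of the latter.

**An almost constant ratio.** For $x\in\mathcal X$, choose $p=\operatorname{rk}(x,y)\ge1$ relations as in the definition of the rank. Their depths are at least $y'$. By (4.1), there are column sets $\mathcal C$ and $\mathcal C'=(\mathcal C\setminus\{c\})\cup\{c'\}$, with $c\in\mathcal C$ and $c'\notin\mathcal C$, on which their directions have minors of size at least $e^{-y}/(2k)$. Put $\varrho(x)=\Delta_{\mathcal C}/\Delta_{\mathcal C'}$. There are $O(1)$ possibilities for $(\mathcal C,c,c')$. We treat them separately, and so assume they are the same for all $x\in\mathcal X$.

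Let $x,x'\in\mathcal X$ with $|x-x'|\le y'/2$. By stability, each direction chosen at $x'$ has exterior product of size less than $e^{-y'}$ with the $p$ directions chosen at $x$. It therefore lies within $O(e^{y-y'})$ of their span. Thus the two $p$-fold exterior products are proportional up to an error $O(e^{y-y'})$, and
$$\varrho(x)/\varrho(x')=1+O(e^{2y-y'}).$$

Let $Y\le z\le y'$. In the relations chosen at $x$, delete the digits at positions below $x-z$. Form the matrix of their values $a_i$, and divide column $i$ by $g_i^{e_i(x)}$. Call the resulting rational matrix $M(x,z)$, and let $Q(x,z)$ be the ratio of its minors on $\mathcal C$ and $\mathcal C'$. Truncation changes the rows $v_i$ by $O(e^{y-z})$, so
$$\varrho(x)=Q(x,z)\,g_c^{e_c(x)}g_{c'}^{-e_{c'}(x)}\big(1+O(e^{2y-z})\big).$$
With $d=e_c(x)-e_c(x')$ and $d'=e_{c'}(x)-e_{c'}(x')$, we obtain
$$\frac{Q(x,z)}{Q(x',z)}\,g_c^{d}g_{c'}^{-d'}=1+O(e^{-z/2}).\tag{7.3}$$

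**The scale $V_0$.** A relation chosen at $x$ has at most $Y^{1-c_1}$ nonzero digits in $[x-Y,x+Y]$. Its start is at most $x+y$, so its digits above $x+Y$ contribute one of $O(1)$ possible values to each entry of $M(x,Y)$. Hence $M(x,Y)$ takes at most $\exp(O(Y^{1-c_1}\log Y))$ values.

Suppose $M(x,Y)=M(x',Y)$ and $|x-x'|\le V_0$. Since $c_2$ is small, (7.3) and (B) force $d=d'=0$, and so $|x-x'|\le\log G$. Therefore $\mathcal X$ has at most $E$ points in each interval of length $V_0$.

**From $V_j$ to $V_{j+1}$.** Suppose $j<j_*$ and $\mathcal X$ has at most $E$ points in each interval of length $V_j$. Discard the points that are not slow candidates for this $j$. By (7.2), this removes $O(\zeta_j|S|)$ points.

For a remaining point $x$, the set $S\setminus D$ has no slot in $[x-h_j',x-h_j)$. So $M(x,h_j')=M(x,h_j)$, and $Q(x,h_j')$ has numerator and denominator $e^{O(h_j)}$.

Let $x,x'$ be remaining points with $|x-x'|\le V_{j+1}$, and take $z=h_j'=h_j(\log V_j)^2$ in (7.3). By (B), the left side either equals $1$ or differs from $1$ by at least $\exp(-O(h_j\log V_j))$. It must therefore equal $1$. By coprimality $d=O(h_j)$, so $|x-x'|=O(h_j)<V_j$. Thus $\mathcal X$ now has at most $E$ points in each interval of length $V_{j+1}$.

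**Conclusion.** After discarding $O(\eta|S|)$ points in total, $\mathcal X$ has at most $E$ points in each interval of length $V_{j_*}$. Each of its points is within $C_0$ of the start of a relation. Lemma 5.2, applied with $\eta/E$, gives $|\mathcal X|=O(\eta|S|)+O_{\eta,L_0}(1)$. ∎

**Proposition 7.3.** *For every $\eta>0$ there is $R(\eta)$ with the following property. Let $\tau$ be good, and let $F$ be a nonempty $\tau$-family whose words are all supported on $S$. Suppose each word has weight at most $W'$ on the slots within $R(\eta)$ of $J(F)$. Then*
$$\log|F|\le(1-\chi)W'+\eta|S|+O_\eta(1).$$

*Proof.* It suffices to prove this for small $\eta$, with $O(\sqrt\eta\,|S|)$ in place of $\eta|S|$. Apply Lemma 7.2 with a large $L_0\ge L^*(\eta)$, and put $R=2\max\mathcal L+1$. Pass to a subfamily whose words agree on $D$. This costs $O(\eta|S|)$ in $\log|F|$.

Let $\mathcal B$ be the set of $L$-blocks meeting $J(F)$. By Lemma 5.2, $|\mathcal B|\le2\eta|S|+O_\eta(1)$. Pass to a further subfamily on which the weights on $I$ and on $I^-$, rounded up to integers, are constant for every $I\in\mathcal B$. These are $2|\mathcal B|$ nonnegative integers with sum $O(|S|+|\mathcal B|)$. So this costs $O(\sqrt\eta\,|S|)+O_\eta(1)$.

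Now split the family into singletons by reducing its diameter one block at a time, from right to left. Blocks outside $\mathcal B$ require no splitting.

In irregular blocks, and in blocks $[t,t+L)$ with $t-L<\tau$, use a factor $3^k$ for each element of $J(F)$. By Lemma 7.2 and (2.1), there are $O(\eta|S|)+O_\eta(1)$ such elements.

In all other blocks use Lemma 7.1. The logarithms of the resulting factors sum to at most $(1-2\chi)W'+\chi W'+O(|\mathcal B|)$. ∎

## 8. The counting theorem

**Theorem 8.1.** *If $\tau$ is good, a $\tau$-family with all weights at most $W$ has $O(e^{(1-\chi/2)W})$ members, uniformly in $\tau$.*

*Proof.* Let $M(W)$ be the supremum of the sizes of these families over all good $\tau$, and put
$$\gamma=\limsup_{W\to\infty}\frac{\log M(W)}W .$$
By Proposition 6.1 and (2.2), both $M(W)$ and $\gamma$ are finite. It suffices to prove $\gamma\le1-\chi$. Suppose that $\gamma>1-\chi$.

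**Weight near the starts.** Put $R_0=C_0+1$. There is $c_3>0$ such that, for large $W$:

> **(8.1)** If $F$ has weights at most $W$ and $\log|F|\ge W/2$, then some word of $F$ has weight at least $c_3W$ on the slots within $R_0$ of $J(F)$.

Indeed, Proposition 6.1 gives $F'\subset F$ with $\log|F'|\ge W/4$ and $|J(F')|=O(W)$. By (2.1), the words of $F'$ are determined by their digits on the $O(W)$ slots within $R_0$ of $J(F')$. If $c_3$ is small, fewer than $e^{W/4}$ reduced words on these slots have weight less than $c_3W$.

**A nearly extremal family.** Let $\varepsilon>0$ be small. By Proposition 6.1, for arbitrarily large $W$ there are a good $\tau$ and a $\tau$-family $F$ with weights at most $W$ such that
$$\log|F|\ge(\gamma-2\varepsilon)W,\qquad |J(F)|=O_\varepsilon(W).$$

We define radii $R_0<R_1<\cdots$ that do not depend on $W$. Given $R_i$, let $P_i$ be the set of slots within $R_i$ of $J(F)$. Then $|P_i|\le K_iW$, with $K_i$ independent of $W$. Choose a set $\mathcal E_i$ of $\lceil1/\varepsilon\rceil$ powers of two, each satisfying
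$$K_i\log(lG+1)\le\varepsilon l\qquad(l\in\mathcal E_i).$$
Choose $\eta_i>0$ so that $\eta_i\big(K_i+l/\log(1+\beta)\big)\le\varepsilon$ for all $l\in\mathcal E_i$. Put $R_{i+1}=R_i+R(\eta_i)$.

Every word of $F$ has weight at most $\varepsilon W$ on $P_{i+1}\setminus P_i$ for some $i\le1/\varepsilon$. Pass to a subfamily $F_1$ on which this $i$ is constant, and on which the weight on $P:=P_i$ lies in a fixed interval $[w_P,w_P+1)$. For large $W$ we can arrange that $\log|F_1|\ge(\gamma-3\varepsilon)W$. By (8.1), $w_P\ge c_3W-1$.

**Sums of random words.** Let $l\in\mathcal E_i$, and let $m_1,\dots,m_l$ be independent uniformly random elements of $F_1$. Add them digit by digit, without carrying. Record three pieces of information.

* $Z_1$ is the restriction of the sum to $P$.
* $Z_2$ lists the slots outside $P$ where at least two summands are nonzero, together with the digits of the sum there.
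* $Z_3$ is the restriction of the sum to all remaining slots.

Write $H$ for Shannon entropy. First,
$$H(Z_1)\le|P|\log(lG+1)\le\varepsilon lW .$$

Next, let $\pi_x$ be the probability that $m_1$ is nonzero at the slot $x$, so that $\sum_x\pi_x=O(W)$. The part of $Z_2$ at $x$ can be encoded by a nonnegative integer of mean $O(\min(l\pi_x,l^2\pi_x^2))$. A nonnegative integer random variable of mean $t$ has entropy at most $(1+t)\log(1+t)-t\log t=O(t^{2/3})$. Summing over powers of two gives
$$\sum_{l\in\mathcal E_i}\frac{H(Z_2)}{l}\ll\sum_{x:\,\pi_x>0}\pi_x\sum_{l\in\mathcal E_i}\min\big((l\pi_x)^{1/3},(l\pi_x)^{-1/3}\big)\ll W .$$
Fix $l\in\mathcal E_i$ with $H(Z_2)=O(\varepsilon lW)$.

Finally, $Z_3$ is a reduced word of weight at most $l(W-w_P)$. Given $Z_1$ and $Z_2$, the number $\sigma(Z_3)$ lies in a known interval of length $le^\tau$. So the possible values of $Z_3$ form at most $l$ $\tau$-families. By the definition of $\gamma$,
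$$H(Z_3\mid Z_1,Z_2)\le(\gamma+\varepsilon)\,l(W-w_P)+O_\varepsilon(1).$$

The triple $(Z_1,Z_2,Z_3)$ determines the set $S=P\cup\bigcup_j\operatorname{supp}m_j$, and $\eta_i|S|\le\varepsilon W$. Apply Proposition 7.3 to the words of $F_1$ supported on $S$. They have weight at most $w_P+1+\varepsilon W$ on $P_{i+1}$. Hence, for each $j$,
$$H(m_j\mid Z_1,Z_2,Z_3)\le(1-\chi)w_P+2\varepsilon W+O_\varepsilon(1).$$

Adding these estimates gives
$$l(\gamma-3\varepsilon)W\le H(m_1,\dots,m_l)\le\gamma l(W-w_P)+(1-\chi)\,l\,w_P+O(\varepsilon lW)+O_\varepsilon(1).$$
Divide by $lW$ and let $W\to\infty$. We obtain $(\gamma-1+\chi)c_3=O(\varepsilon)$. Neither $c_3$ nor the implied constant depends on $\varepsilon$, so this is a contradiction for small $\varepsilon$. ∎

## 9. Proof of Theorem 1

Let $N$ be large. We find a good $\tau$ with $|\tau+N|\le2N\Lambda_0^{-q}$ and $Z(\tau)\le z_0$. Cells again refer to $\Lambda_0$.

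**A random good $\tau$.** Call a child of a level-$n$ cell *admissible* if neither it nor either of its neighbours meets $B_n$. At most $6\cdot3^k+2\le\Lambda_0/2$ children are inadmissible.

Let $n_1$ be the largest integer with $\Lambda_0^{n_1+q}\le2N$. Start from the level-$n_1$ cell containing $-N$. Pass repeatedly to a uniformly random admissible child until level $1$ is reached, and choose $\tau$ uniformly in the final cell. Then $\tau$ is good and $|\tau+N|\le2N\Lambda_0^{-q}$. Conditional on its level-$n$ cell, the density of $\tau$ is at most $2^n$ times the uniform density on that cell.

Identify the words of $\mathcal W(\tau)$ with vectors $A\in\mathbb Z^k$, as in §2. Call a word *short* if $|A|\le N^{1/(2C_1)}$, and *long* otherwise.

**Short words.** Given a short $A$, let $n\ge1$ be least with $\Lambda_0^n\ge C_1|A|^{C_1}$. Then $n\le n_1$, and $2^n\le4|A|^{\theta/2}$ by the choice of $\Lambda_0$. Apply Lemma 3.3 on level-$n$ cells with $y=1,2,4,\dots$. This gives
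$$\mathbb E\,\big(1+|\langle u(\tau),A\rangle|\big)^{-2}\le C_*(\log g)^{-\theta}|A|^{-\theta/2}.$$
Since $\varepsilon_0<\theta/2$, Lemma 3.1 gives $\sum_{A\neq 0}e^{-w(A)}|A|^{-\theta/2}\le C_*$. So we can fix a good $\tau$ for which the short words contribute at most $C_*(\log g)^{-\theta}$ to $Z(\tau)$. This is at most $z_0/2$ once $g_0(k,\kappa)$ is large enough.

**Long words.** Fix $W_0$ and an integer $Y_0\geq1$. We claim that, for large $N$, no long word $m$ satisfies both $w(m)\le W_0$ and $|\sigma(m)|\le Y_0e^\tau$.

Such a word has $s-\tau\gg\log N$, where $s$ is its start. Hence its depth is at least $(s-\tau)/2$. It has a bounded number of nonzero digits, so by (5.1) and $\nu(n)\to\infty$, its start does not lie in a protected zone. Therefore
$$s-\tau\ge\Lambda_0^{-q-2}|\tau| .$$

The nonzero terms $m(i,j)g_i^j$ form a nondegenerate tuple. Indeed, in a vanishing subsum, coprimality forces the contribution of each base to be an integer. The digits at negative positions contribute less than $1$ in absolute value in each base, so none of them occurs. The slot $(1,0)$ alone cannot give a vanishing subsum.

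Clear denominators, whose product is at most $e^{k|\tau|}$, and apply (E). This gives $|\sigma(m)|\gg_{W_0,\varepsilon}e^{s-\varepsilon|\tau|}$ for every $\varepsilon>0$. With $\varepsilon=\Lambda_0^{-q-2}/2$, it contradicts $|\sigma(m)|\le Y_0e^\tau$. The claim follows.

For each integer $z$, the long words with $e^{-\tau}\sigma(m)\in[z,z+1)$ form a $\tau$-family. By Theorem 8.1, the sum of $e^{-w(m)}$ over this family is $O(1)$. If $|z|<Y_0$, the claim improves this to $O(e^{-\chi W_0/2})$. So the long words contribute
$$O\big(e^{-\chi W_0/2}+Y_0^{-1}\big)$$
to $Z(\tau)$. This is at most $z_0/2$ if we choose $W_0$ and $Y_0$ large, and then $N$ large.

**Conclusion.** By Lemma 3.2, for every $q$ and all large $N$ there is $X$ with $|\log X-N|\le2N\Lambda_0^{-q}$ and $\mathcal N(X)\asymp_{k,\kappa}X^\alpha$. Since $q$ is arbitrary, this is the second assertion of Theorem 1. The first follows because $\mathcal N$ is nondecreasing, and $\alpha\geq 1-k\log(1/\kappa)/\log g_0>0$. Corollary 2 is the case $g_i=p_i$, $D_i=(p_i+1)/2$. ∎
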